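\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\CS}{\mathcal S}
\newcommand{\CF}{\mathcal F}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Size of Fourier--Jacobi coefficients of matrix index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ramanujan--Petersson bound $\|\phi_M\|^2\ll(\det M)^{k-(m+1)/2+\eps}$ for all Fourier--Jacobi coefficients with $m\times m$ index of an arbitrary Siegel cusp form of weight $k$ and degree $n\geq 11m-2$. The exponent is optimal, and no condition is imposed on the shape or the arithmetic of $M$.
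\end{abstract}

\maketitle

\section{Introduction}

\subsection{Estimates of Siegel cusp forms}

For elliptic cusp forms, the size of Fourier coefficients is governed by Hecke eigenvalues. In higher degree Hecke theory relates only a small part of the coefficients to each other, and the known bounds are far from the expected ones. A Siegel modular form has an expansion along each maximal parabolic subgroup. In this paper we obtain the optimal bound for the coefficients of these expansions whenever the size of the index is at most a fixed fraction of the degree.

\subsubsection{Fourier--Jacobi expansion}
Let $\HH_n$ be the Siegel upper half-space and $\CS_n$ the set of positive definite half-integral symmetric $n\times n$ matrices. We write $e(x)=e^{2\pi ix}$ and $T[U]=U\tp TU$. Throughout,
\[
F(Z)=\sum_{T\in\CS_n}a(T)e(\tr TZ)
\]
is a fixed non-zero cusp form of weight $k$ for $\Sp_{2n}(\Z)$. It is not assumed to be a Hecke eigenform. Implied constants may depend on $F$ and on the small parameters $\eps$ and $\eta$.

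Let $n=\ell+m$ and $Z=\left(\begin{smallmatrix}\tau&z\\ z\tp&\tau'\end{smallmatrix}\right)$ with $\tau\in\HH_\ell$, $\tau'\in\HH_m$ and $z\in\C^{\ell\times m}$. Then
\[
F(Z)=\sum_{M\in\CS_m}\phi_M(\tau,z)\,e(\tr M\tau'),
\]
where $\phi_M$ is a Jacobi cusp form of degree $\ell$ and index $M$.

\subsubsection{Petersson norm}
Put $\tau=u+iv$ and $z=x+iy$. The function
\[
\Psi_M(\tau)=(\det v)^{k-m}\int_{\C^{\ell\times m}/(\tau\Z^{\ell\times m}+\Z^{\ell\times m})}
|\phi_M(\tau,z)|^2e^{-4\pi\tr(Mv^{-1}[y])}\,dx\,dy
\]
is invariant under $\Gamma=\Sp_{2\ell}(\Z)$. By cuspidality it decays exponentially on Siegel's fundamental domain $\CF$. Up to a constant factor, the Petersson norm is given by
\[
\|\phi_M\|^2=\int_\CF\Psi_M\,d\mu,\qquad d\mu=(\det v)^{-\ell-1}du\,dv .
\]
For $m=n$ we put $\|\phi_M\|=|a(M)|$.

\subsection{Growth of the coefficients}
Hecke's argument gives $\|\phi_M\|^2\ll(\det M)^k$. The average size is known from the Rankin--Selberg method. Below, $[M]$ runs over $\GL_m(\Z)$-classes.

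\begin{theorem}[\cite{KS}, \cite{Y}]\label{RS-thm}
The series $\sum_{[M]}|\Aut M|^{-1}\|\phi_M\|^2(\det M)^{-s}$ converges for $\operatorname{Re}s>k$ and has a pole at $s=k$.
\end{theorem}

There are about $X^{(m+1)/2}$ classes with $\det M\leq X$. Hence the analogue of the Ramanujan--Petersson bound is
\begin{equation}\label{RP}
\|\phi_M\|^2\ll(\det M)^{k-\frac{m+1}2+\eps},
\end{equation}
and no smaller exponent is possible. For $m=1$ this is a conjecture of W.~Kohnen (see \cite{K}, \cite{KP}). For $m=n$ it is the conjecture of H.~Resnikoff and R.~Salda\~na \cite{RS}. The latter is known to fail for certain lifts, so some restriction on $m$ is needed for general $F$.

S.~B\"ocherer and Kohnen used coefficients of matrix index, with $m=n-1$, to prove the following.

\begin{theorem}[\cite{BK}]\label{BK-thm}
Let $n\geq2$, $k>n+1$ and $\alpha_n^{-1}=4(n-1)+4\lfloor\frac{n-1}2\rfloor+\frac2{n+2}$. Then
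\[
a(T)\ll(\det T)^{\frac k2-\frac1{2n}-(1-\frac1n)\alpha_n+\eps}.
\]
\end{theorem}

Smaller weights are treated in \cite{Br}. In these works an individual norm $\|\phi_M\|$ is bounded by applying Landau's method to the series of Theorem~\ref{RS-thm}, which gives only a small saving. Our main result gives the full saving $(m+1)/2$.

\begin{theorem}\label{main-thm}
Let $m\geq1$ and $n\geq 11m-2$. Then \eqref{RP} holds for every $\eps>0$ and all $M\in\CS_m$.
\end{theorem}

The successive minima of $M$ may have very different sizes, and $M$ may be highly degenerate modulo primes. A cruder form of the argument applies to every $m$.

\begin{theorem}\label{second-thm}
Let $n\geq4$ and $1\leq m\leq n$. Then
\[
\|\phi_M\|^2\ll(\det M)^{k-\frac{m+1}2+\sigma_m+\eps},\qquad
\sigma_m=\sqrt n+\frac1{2m}\sum_{j=1}^m\max(0,3j-n).
\]
In particular, $a(T)\ll(\det T)^{\frac k2-\frac n{12}+\sqrt n}$ for all $T\in\CS_n$.
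\end{theorem}

The last bound is of interest only for large $n$. It is then asymptotically one third of the Resnikoff--Salda\~na saving, whereas the saving in Theorem~\ref{BK-thm} tends to zero.

The proof alternates between two reductions. We majorize $\|\phi_M\|^2$ by a positive sum over all forms $T$ representing $M$. The invariance of $\Psi_M$ allows us to move this sum into the fundamental domain, where only $T$ with $\det T\ll\det M$ are seen. Such a form $T$ has small determinant for its rank. We can therefore bound its representations of $M$ by its representations of matrices $M'$ of much smaller determinant, with weights that do not depend on $T$. Summing over $T$ again returns us to the original problem, now for $M'$. Because the weights are independent of $T$, we never need to know how $|a(T)|^2$ is distributed among the classes of a given size.

The first reduction is a Rankin--Selberg unfolding. The device of estimating an invariant norm at a point where a non-invariant majorant is small is used for sup norms in \cite{R}. The second reduction rests on Hardy's circle method for theta series. For other bounds on representation numbers that are uniform in the form, see \cite{BD} and \cite{W}.

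\subsubsection{The remaining range}
We do not prove \eqref{RP} for $n<11m-2$, and we do not expect the constant $11$ to be optimal. Theorem~\ref{second-thm} suggests that \eqref{RP} should hold at least up to about $m=n/3$.

\subsubsection{Remark: $m=1$}
Theorem~\ref{main-thm} contains Kohnen's conjecture in degree $n\geq9$. The conjecture was proved for Saito--Kurokawa lifts in \cite{KSe} and for Duke--Imamo\u{g}lu--Ikeda lifts in \cite{KP}. Degree two lies outside our range. There, estimates for individual norms $\|\phi_M\|$ have recently led to a saving of $5/12$ for Fourier coefficients \cite{A}, and conditional bounds appear in \cite{PPSS}.

\section{Petersson norms, representation numbers and lattices}

\subsection{A positive majorant}
Fix $\eta>0$. Let $r(T,M)$ be the number of $U\in\Z^{n\times m}$ with $T[U]=M$, and put
\[
\omega(T)=\frac{|a(T)|^2}{|\Aut T|\,(\det T)^{k+\eta}},\qquad
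D(M)=\sum_{[T]}\omega(T)(\det T)^{m/2}\,r(T,M).
\]
The number $D(M)$ depends only on the class of $M$. We allow $m=0$, with the convention $\det M=r(T,M)=1$ and $\phi_M=F$.

\begin{proposition}\label{cutoff}
Let $0\leq m\leq n$. The sum $D(M)$ is finite. There is a constant $K\geq 1$, independent of $M$, such that
\begin{align}
\|\phi_M\|^2&\ll(\det M)^{k-\frac n2+\eta}D(M),\label{norm-bd}\\
D(M)&\ll\sum_{[T]:\ \det T\leq K\det M}\omega(T)(\det T)^{m/2}\,r(T,M).\label{cut-bd}
\end{align}
\end{proposition}

\begin{proof}
For $m=n$ this is clear, since $r(M,M)=|\Aut M|$ and $r(T,M)>0$ implies $\det T\leq\det M$. Let $\ell\geq1$ and $\Delta=\det M$. Denote by $r^*(T,M)$ the number of primitive representations, and by $D^*(M)$ the corresponding sum.

For $T=\left(\begin{smallmatrix}S&J/2\\ J\tp/2&M\end{smallmatrix}\right)$ put $T'=S-\frac14JM^{-1}J\tp$, so that $\det T'=\det T/\Delta$. We have
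\[
\tr(Sv)+\tr(J\tp y)+\tr(Mv^{-1}[y])=\tr(T'v)+\tr\big(Mv^{-1}[y+\tfrac12vJM^{-1}]\big).
\]
We apply Parseval's identity in $u$ and $x$. The translations of $J$ by $2\Z^{\ell\times m}M$ then unfold the $y$-integral to a complete Gaussian integral. This gives
\begin{equation}\label{const-term}
\int_{u\bmod 1}\Psi_M\,du=c\,\Delta^{-\ell/2}(\det v)^{k-\frac m2}
\sum_{S}\ \sum_{J\bmod 2\Z^{\ell\times m}M}|a(T)|^2e^{-4\pi\tr T'v}.
\end{equation}
Here and below, $c$ denotes positive constants independent of $M$.

The subgroup of $\GL_n(\Z)$ fixing the last $m$ basis vectors is $\GL_\ell(\Z)\ltimes\Z^{m\times\ell}$. It acts on the matrices $T$ with lower right block $M$. If each orbit is weighted by the inverse order of its stabilizer, then the orbits inside a class $[T]$ have total weight $r^*(T,M)/|\Aut T|$.

Let $\Gamma_\infty\subset\Gamma$ be the Siegel parabolic subgroup and $s=\frac{\ell+1}2+\eta$. For $X\geq0$ put
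\begin{gather*}
I(X)=\int_{\Gamma_\infty\backslash\HH_\ell,\ \det v\geq X}\Psi_M\,(\det v)^s\,d\mu,\\
W(X)=\int_{v>0,\ \det v\geq X}(\det v)^{k-\frac m2+\eta-\frac{\ell+1}2}e^{-4\pi\tr v}\,dv .
\end{gather*}
Unfolding \eqref{const-term} over $\GL_\ell(\Z)$, we obtain
\begin{equation}\label{unfold}
I(X)=c\,\Delta^{k-\frac n2+\eta}\sum_{[T]}\omega(T)(\det T)^{m/2}\,r^*(T,M)\,W\Big(\frac{X\det T}{\Delta}\Big).
\end{equation}

Since $s>\frac{\ell+1}2$, Braun's convergence theorem (see \cite{F}, Kap.~I, \S5) gives
\[
E(\tau):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}(\det\operatorname{Im}\gamma\tau)^s\ll(\det v)^s\qquad(\tau\in\CF).
\]
Also, $\det v\geq c_0>0$ on $\CF$. The invariance of $\Psi_M$ now yields
\begin{equation}\label{chain}
I(0)=\int_\CF\Psi_ME\,d\mu\ll\int_\CF\Psi_M(\det v)^s\,d\mu\leq I(c_0),
\end{equation}
uniformly in $M$. The last integral over $\CF$ is finite. As $F\neq0$, it follows from \eqref{unfold} that $W(0)$ and all $D^*(M)$ are finite. In particular $W(X)\to0$ as $X\to\infty$. Moreover $\|\phi_M\|^2\leq c_0^{-s}I(0)$, which proves \eqref{norm-bd}.

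Let $D_K^*(M)$ be the part of $D^*(M)$ with $\det T\leq K\Delta$. By \eqref{unfold} and \eqref{chain},
\[
W(0)D^*(M)\ll W(0)D_K^*(M)+W(c_0K)D^*(M),
\]
with a constant independent of $K$ and $M$. For large $K$ the last term is absorbed in the left side. Hence $D^*(M)\ll D_K^*(M)$.

Finally, $r(T,M)=\sum_gr^*(T,M[g^{-1}])$. Here $g$ runs over the finitely many left $\GL_m(\Z)$-classes of non-singular integral matrices with $M[g^{-1}]\in\CS_m$. Since $\det M[g^{-1}]\leq\Delta$, summing over $g$ gives the finiteness of $D(M)$ and \eqref{cut-bd}.
\end{proof}

We normalize $D(M)$ by
\[
d(M)=(\det M)^{-\frac{n-m-1}2}D(M).
\]
Then \eqref{norm-bd} reads
\begin{equation}\label{norm-d}
\|\phi_M\|^2\ll(\det M)^{k-\frac{m+1}2+\eta}\,d(M).
\end{equation}

\subsection{Lattices}
Let $L$ be a Euclidean lattice of rank $\rho$. We write $Q(x)=\frac12\la x,x\ra$, and denote by $L^*$ the dual lattice and by $\det L$ the Gram determinant. Let $\lambda_1\leq\dots\leq\lambda_\rho$ be the successive minima of $Q$, and let $V_L(X)=\#\{x\in L:Q(x)\leq X\}$. We use the following standard facts from the geometry of numbers:
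\begin{equation}\label{gon}
\begin{gathered}
\lambda_1\cdots\lambda_\rho\asymp\det L,\qquad
V_L(X)\asymp\prod_{i}\big(1+(X/\lambda_i)^{1/2}\big),\\
\sum_{x\in\xi+L}e^{-Q(x)/X}\ll V_L(X)\quad(\xi\in L\otimes\R).
\end{gathered}
\end{equation}
The constants depend only on $\rho$. The lattice is \emph{even} if $Q(L)\subset\Z$. In that case $L\subset L^*$ and $\lambda_1\geq1$.

For $\xi\in L^*$ put
\[
N(L,\xi)=\#\{x\in\xi+L:Q(x)=Q(\xi)\}.
\]
The next proposition compares this number with a count of much shorter vectors of $L$. It is proved in the Appendix.

\begin{proposition}\label{compare}
Fix $\rho\geq9$, $K_1\geq1$ and $\eps>0$. Let $L$ be an even lattice of rank $\rho$, let $\xi\in L^*$, and suppose that $t=Q(\xi)$ is sufficiently large and that
\[
\det L\leq K_1t^{(\rho-4)/5}.
\]
Let $B\leq t^{K_1}$ be a positive even integer such that $\xi\in L\otimes\Z_p$ and $t\in\Z_p^\times$ for all primes $p\nmid B$. Denote by $g(\nu)$ the largest divisor of $\nu$ composed of primes dividing $B$. Then
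\[
N(L,\xi)\ll t^{\frac\rho2-1+\eps}\,\Sigma,\qquad
\Sigma=\sum_{x\in L,\ 0<Q(x)\leq\sqrt t}\frac{g(Q(x))}{Q(x)^{\rho/2}} .
\]
The implied constant and the threshold for $t$ depend only on $\rho$, $K_1$ and $\eps$.
\end{proposition}

We shall also use the elementary fact that $O((XB)^\eps)$ integers up to $X$ are composed of primes dividing a given integer $B$. In the setting above it gives
\begin{equation}\label{g-sum}
\sum_{\nu\leq t}\frac{g(\nu)}\nu\ll t^\eps .
\end{equation}

\subsection{The last column}\label{column}
Let $M\in\CS_m$ be Minkowski reduced, with $m\geq 1$, and let $M_1$ be its upper left block of size $m-1$. Put
\[
\Delta=\det M,\qquad\Delta_1=\det M_1,\qquad t=\Delta/\Delta_1,\qquad\rho=n-m+1 .
\]
By reduction theory, $t$ is comparable with the largest diagonal entry of $M$. Therefore
\begin{equation}\label{reduced}
\Delta_1\ll t^{m-1},\qquad\Delta\ll t^m .
\end{equation}

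Given $T\in\CS_n$, we view $\Z^n$ as an even lattice with $Q(x)=T[x]$. Let $U_1$ be a representation of $M_1$ by $T$, and let $L=L(T,U_1)$ be the orthogonal complement in $\Z^n$ of the columns of $U_1$. It is an even lattice of rank $\rho$ with the following properties.

\begin{enumerate}
\item[(a)] \emph{We have $\det L\ll\Delta_1\det T$.} Let $\Lambda$ be the primitive closure of the lattice spanned by the columns of $U_1$. Then $\Z^n/(\Lambda\oplus L)$ embeds into $\Lambda^*/\Lambda$. Hence $\det L\leq\det\Lambda\cdot\det(2T)$, and $\det\Lambda\leq\det(2M_1)$.

\item[(b)] \emph{The number of extensions $(U_1,x)$ of $U_1$ to a representation of $M$ is either $0$ or $N(L,\xi)$ for some $\xi\in L^*$ with $Q(\xi)=t$.} Indeed, take for $\xi$ the orthogonal projection to $L\otimes\R$ of one such $x$. Any other differs from it by an element of $L$.

\item[(c)] \emph{Let $B=2\det(2M)\det(2M_1)$. For $p\nmid B$ we have $t\in\Z_p^\times$ and $\xi\in L\otimes\Z_p$.} The second statement holds because the columns of $U_1$ span a unimodular sublattice of $\Z_p^n$, which is therefore an orthogonal summand.

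\item[(d)] \emph{The pairs $(U_1,x)$ with $x\in L(T,U_1)$ and $Q(x)=\nu>0$ are exactly the representations by $T$ of the block diagonal matrix $M_1\perp\nu$.}
\end{enumerate}

Note that $t$ and $B$ depend only on $M$.

\section{Proof of Theorems \ref{main-thm} and \ref{second-thm}}

There are finitely many classes $[M]$ of bounded determinant, and $d(M)$ is finite for each of them. We argue by induction on $\det M$. By \eqref{reduced}, we may assume in the inductive step that $t$ is large.

\subsection{}
Let $n\geq11m-2$. This condition is equivalent to $2m-1\leq(\rho-4)/5$, and it implies $\rho\geq9$. If $\det T\leq K\Delta$, then (a) and \eqref{reduced} give
\[
\det L\ll\Delta_1\Delta\ll t^{2m-1}\leq t^{(\rho-4)/5}.
\]
Also $B\ll t^{2m-1}$. By (b) and (c), Proposition~\ref{compare} bounds the number of extensions of each $U_1$. Summing over $U_1$ and using (d), we find that
\[
r(T,M)\ll t^{\frac\rho2-1+\eps}\sum_{\nu\leq\sqrt t}\frac{g(\nu)}{\nu^{\rho/2}}\,r(T,M_1\perp\nu)
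\qquad(\det T\leq K\Delta).
\]
The weights on the right do not depend on $T$. We insert this bound into \eqref{cut-bd} and drop the restriction on $\det T$ by positivity. The result is
\[
D(M)\ll t^{\frac\rho2-1+\eps}\sum_{\nu\leq\sqrt t}\frac{g(\nu)}{\nu^{\rho/2}}\,D(M_1\perp\nu).
\]
Now $\frac\rho2-1=\frac{n-m-1}2$ and $\det(M_1\perp\nu)=\Delta\nu/t$. Together with \eqref{g-sum}, this gives
\begin{equation}\label{recursion}
d(M)\ll t^\eps\sum_{\nu\leq\sqrt t}\frac{g(\nu)}\nu\,d(M_1\perp\nu)\ll t^{2\eps}\max_{\nu\leq\sqrt t}d(M_1\perp\nu).
\end{equation}

Suppose that $d(M')\leq C(\det M')^{6\eps}$ for all $M'\in\CS_m$ with $\det M'<\Delta$. Then \eqref{recursion} gives
\[
d(M)\leq C_0\,t^{2\eps}\cdot C\big(\Delta/\sqrt t\big)^{6\eps}=C_0\,t^{-\eps}\cdot C\Delta^{6\eps},
\]
with $C_0$ independent of $C$. For large $t$ we have $C_0t^{-\eps}\leq1$. Choosing $C$ to cover the finitely many remaining classes, we conclude that $d(M)\ll(\det M)^{6\eps}$ for all $M$. Since $\eps$ and $\eta$ are arbitrary, \eqref{norm-d} proves Theorem~\ref{main-thm}.\qed

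\subsection{}
Now let $n\geq4$ and $1\leq m\leq n$. Put $\theta=2/\sqrt n$ and $\sigma_0=\sqrt n$. We prove that
\[
d(M)\ll(\det M)^{\sigma_m}
\]
by induction on $m$ and, for fixed $m$, on $\det M$. For $m=0$ this is the finiteness of $D(M)$.

In place of Proposition~\ref{compare} we use only \eqref{gon}, which gives
\[
N(L,\xi)\ll V_L(t)\ll t^{\theta\rho/2}\,V_L(t^{1-\theta}).
\]
We separate the zero vector of $L$ and apply \eqref{cut-bd}, (b) and (d). In the term coming from the zero vector we use $(\det T)^{1/2}\ll\Delta^{1/2}$. This gives
\[
D(M)\ll t^{\theta\rho/2}\Big(\Delta^{1/2}D(M_1)+\sum_{\nu\leq t^{1-\theta}}D(M_1\perp\nu)\Big).
\]
We have $\theta\rho/2\leq\sqrt n$ and $\sum_{\nu\leq X}\nu^{\rho/2-1}\ll X^{\rho/2}$. Hence, after normalization,
\begin{equation}\label{recursion2}
d(M)\ll\Delta\,t^{\sqrt n-\frac{n-m}2}\,d(M_1)+t\max_{\nu\leq t^{1-\theta}}d(M_1\perp\nu).
\end{equation}

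By the induction on $m$, the first term is
\[
\ll\Delta^{1+\sigma_{m-1}}\,t^{-\left(\sigma_{m-1}-\sqrt n+\frac{n-m}2\right)} .
\]
The exponent of $t$ is non-positive and $t\gg\Delta^{1/m}$. So this term is $O(\Delta^\sigma)$ with
\[
m\sigma=(m-1)\sigma_{m-1}+\sqrt n+\tfrac12(3m-n)\leq m\sigma_m .
\]

Suppose that $d(M')\leq C(\det M')^{\sigma_m}$ for smaller determinants. Then the second term of \eqref{recursion2} is at most $Ct^{1-\theta\sigma_m}\Delta^{\sigma_m}\leq Ct^{-1}\Delta^{\sigma_m}$. Thus
\[
d(M)\leq C_1(1+C/t)\Delta^{\sigma_m}
\]
with $C_1$ independent of $C$. The induction closes once $C$ and $t$ are at least $2C_1$. By \eqref{norm-d}, this proves the first bound of Theorem~\ref{second-thm}.

The bound for $a(T)$ is the case $m=n$, because
\[
\frac{n+1}2-\sigma_n=\frac1n\sum_{j=1}^n\min\Big(j,\frac{n-j}2\Big)-\sqrt n\geq\frac n6-1-\sqrt n>\frac n6-2\sqrt n .
\]
\qed

\appendix
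\section{Proof of Proposition \ref{compare}}

\subsection{Theta series near a rational point}
Let $L$ be any even lattice of rank $\rho$. Let $e_1\mid e_2\mid\dots\mid e_\rho$ be the elementary divisors of $L^*/L$, so that $\det L=\prod e_i$. For $\xi\in L^*$ and a parameter $t\geq1$ put
\[
\Theta_{L,\xi}(\alpha)=\sum_{x\in\xi+L}e\big((\alpha+i/t)Q(x)\big).
\]
Let $\alpha=a/q+\beta$ with $(a,q)=1$, and put $\zeta=\beta+i/t$ and $H=q^2(1+t^2\beta^2)$. Poisson summation gives
\begin{equation}\label{poisson}
\Theta_{L,\xi}(\alpha)=\frac{e(aQ(\xi)/q)}{(-i\zeta)^{\rho/2}\sqrt{\det L}}
\sum_{w\in L^*}G(w)\,e\Big(\frac{\la w,\xi\ra}q-\frac{Q(w)}{q^2\zeta}\Big),
\end{equation}
where
\[
G(w)=q^{-\rho}\sum_{h\in L/qL}e\Big(\frac{aQ(h)+\la a\xi+w,h\ra}q\Big).
\]
The last exponential in \eqref{poisson} has modulus $e^{-2\pi Q(w)t/H}$.

On expanding $|G(w)|^2$ we obtain $q^{-\rho}$ times the sum of a character over $(L\cap qL^*)/qL$. This group has order $\gamma=\prod_i(q,e_i)$. Hence $G$ is supported on a single coset of the lattice $L_1=L+qL^*$, and
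\begin{equation}\label{gauss}
|G(w)|\leq\gamma^{1/2}q^{-\rho/2}=\prod_i\big((q,e_i)/q\big)^{1/2}.
\end{equation}

\begin{lemma}\label{weyl}
We have $\sum_{w\in L^*}|G(w)|e^{-Q(w)}\ll q^{-\rho/2}\sqrt{\det L}$. Consequently,
\[
\Theta_{L,\xi}(\alpha)\ll t^{\rho/2}H^{-\rho/4}\qquad\text{if }H\leq2t .
\]
The constants depend only on $\rho$.
\end{lemma}

\begin{proof}
We have $[L_1:L]=\det L/\gamma$. Let $\Lambda\subset L_1$ be a sublattice of any rank. The inner products between a basis of $\Lambda$ and a basis of $\Lambda\cap L$ form a non-singular integral matrix. Its determinant is $\pm[\Lambda:\Lambda\cap L]\det\Lambda$, so $\det\Lambda\geq\gamma/\det L$.

Take $\Lambda$ to be the intersection of $L_1$ with the real span of its vectors with $Q\leq1$. By \eqref{gon},
\[
V_{L_1}(1)\ll(\det\Lambda)^{-1/2}\leq(\det L/\gamma)^{1/2}.
\]
The first claim now follows from \eqref{gon} and \eqref{gauss}. The second follows from \eqref{poisson}, since $|q\zeta|^{-\rho/2}=t^{\rho/2}H^{-\rho/4}$.
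\end{proof}

\subsection{The singular series}
From now on we assume the hypotheses of Proposition~\ref{compare}, with $\eps$ small. Put $R=t^{1/5}$, so that $\det L\ll R^{\rho-4}$. The polynomial $f(h)=Q(\xi+h)-t$ on $L$ has integer coefficients. The function
\[
A(q)=q^{-\rho}\sum_{\substack{a\bmod q\\(a,q)=1}}\ \sum_{h\in L/qL}e\big(af(h)/q\big)
\]
is multiplicative. For a prime $p$ write $b_i=b_i(p)=\operatorname{ord}_pe_i$, and put
\[
\fd=\prod_{p\mid B}p^{\lfloor(b_1+b_2)/2\rfloor}.
\]

\begin{lemma}\label{series}
We have $\sum_{q\leq R}|A(q)|\ll t^\eps\fd$.
\end{lemma}

\begin{proof}
Let $j\geq1$ and $\kappa=\sum_i\max(0,j-b_i)$, so that $\kappa\geq2j-b_1-b_2$. By \eqref{gauss} we have $|A(p^j)|\leq p^{j-\kappa/2}$. In particular $|A(2^j)|\leq2^{(b_1+b_2)/2}$, and $|A(p^j)|\leq p^{j(1-\rho/2)}$ if $p\nmid\det L$.

For odd $p$, diagonalize $Q$ over $\Z_p$. The normalized sum over $h$ is then a product of one-dimensional Gauss sums. Either it vanishes for all $a$, or it equals
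\[
\epsilon\,p^{-\kappa/2}\Big(\frac ap\Big)^\kappa e(ac/p^j),
\]
where $|\epsilon|=1$, $c\in\Z$, and $\epsilon$ and $c$ do not depend on $a$. If $\kappa$ is odd, the sum of $(\frac ap)e(ac/p^j)$ over $a$ has modulus at most $p^{j-1/2}$. So for either parity of $\kappa$,
\[
|A(p^j)|\leq p^{j-\lceil\kappa/2\rceil}\leq p^{\lfloor(b_1+b_2)/2\rfloor}.
\]

If $p\nmid B$, a translation over $\Z_p$ turns $f$ into $Q(h)-t$ with $t$ a unit. By Euler's identity, every zero of this polynomial modulo $p$ is non-singular. Hence $A(p^j)=0$ for $j\geq2$. Moreover, $1+A(p)$ is $p$ times the proportion of zeros modulo $p$, and so lies in $[0,2]$. Thus $|A(p^j)|\leq1$ for all $j$.

Write $q=q_1q_2$, where $q_1$ is composed of primes dividing $B\det L$ and $q_2$ is coprime to $B\det L$. We have shown that $A(q)\ll\fd\,q_2^{1-\rho/2}$. There are $O(t^\eps)$ possible $q_1\leq R$, and the sum over $q_2$ converges.
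\end{proof}

\begin{lemma}\label{lower}
We have $\fd\,(\det L)^{-1/2}\ll\Sigma$ and $V_L(R)\ll R^{\rho/2}\,\Sigma$.
\end{lemma}

\begin{proof}
Choose a basis $x_1,\dots,x_\rho$ of $L$ such that the vectors $x_i/e_i$ form a basis of $L^*$. Then $\la x_i,L\ra\subset e_i\Z$. Put
\[
\iota=\prod_{p\mid B}p^{\lfloor(b_2-b_1)/2\rfloor},\qquad L'=\Z\iota x_1+\Z x_2+\dots+\Z x_\rho .
\]
The integer $\iota\fd$ divides both $\iota^2e_1$ and $e_2$. Hence it divides $2Q(x)$ for every $x\in L'$, and $g(Q(x))\geq\iota\fd/2$ for non-zero $x\in L'$.

Since $\iota^2\leq e_2\leq(\det L)^{1/(\rho-1)}$, we have $\det L'=\iota^2\det L\ll R^\rho$. So $L'$ has a non-zero vector with $Q\leq\sqrt t$. By \eqref{gon}, it then has $\gg t^{\rho/4}/(\iota\sqrt{\det L})$ such vectors. Each contributes $\gg\iota\fd\,t^{-\rho/4}$ to $\Sigma$. This proves the first bound.

For the second, note that $\lambda_1\ll R^{1-4/\rho}$, so $\lambda_1\leq R$ for large $t$. Hence at least half of the vectors counted by $V_L(R)$ are non-zero. Each of these contributes at least $R^{-\rho/2}$ to $\Sigma$.
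\end{proof}

\subsection{The circle method}
Since $Q(x)-t\in\Z$ on $\xi+L$, we have
\[
N(L,\xi)=e^{2\pi}\int_{\R/\Z}\Theta_{L,\xi}(\alpha)e(-\alpha t)\,d\alpha .
\]
The major arcs are given by $q\leq R$ and $|\beta|\leq R/(qt)$. For large $t$ they are disjoint.

\subsubsection{Minor arcs}
By Dirichlet's theorem, every $\alpha$ has an approximation with $q\leq\sqrt t$ and $|\beta|\leq1/(q\sqrt t)$. For it we have $H\leq2t$. On the minor arcs, either $q>R$ or $|\beta|>R/(qt)$. By Lemmas~\ref{weyl} and~\ref{lower}, these arcs contribute
\[
\ll t^{\frac\rho2-1}\sum_{q\geq1}q^{1-\frac\rho2}\min(1,q/R)^{\frac\rho2-1}
\ll t^{\frac\rho2-1}R^{2-\frac\rho2}\ll\frac{t^{\rho/2-1}}{\sqrt{\det L}}\ll t^{\frac\rho2-1}\Sigma .
\]

\subsubsection{Major arcs}
Let $L_0$ be the intersection of $L$ with the real span of its vectors with $Q\leq t^{1-\eps}R^{-2}$, and let $j$ be the rank of $L_0$. Since $\lambda_3^{\rho-2}\ll\det L$, we have $\lambda_3\ll R$, and so $j\geq3$.

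Every non-zero $w\in L_0^*$ has a non-zero integral inner product with one of the vectors spanning $L_0\otimes\R$. Hence $Q(w)\geq R^2t^{\eps-1}/4$. On the major arcs $H\leq2R^2$, so that $Q(w)t/H\geq t^\eps/8$. By the first part of Lemma~\ref{weyl}, the terms $w\neq0$ of \eqref{poisson} for the lattice $L_0$ are therefore smaller than any power of $t$ in total. Thus, on the major arcs and for every $\xi_0\in L_0^*$,
\begin{equation}\label{major}
\Theta_{L_0,\xi_0}(\alpha)=\frac{t^{j/2}}{\sqrt{\det L_0}}
\left(\frac{e(aQ(\xi_0)/q)\,G(0)}{(1-it\beta)^{j/2}}+O(t^{-1})\right),
\end{equation}
where $G$ is the Gauss sum of $(L_0,\xi_0)$. We distinguish two cases.

\emph{Case $L_0=L$.} The range of $\beta$ does not depend on $a$, so the sum over $a$ produces $A(q)$. By \eqref{major} and Lemmas~\ref{series} and~\ref{lower}, the major arcs contribute
\[
\ll\frac{t^{\rho/2-1}}{\sqrt{\det L}}\sum_{q\leq R}|A(q)|\ll t^{\frac\rho2-1+\eps}\,\Sigma .
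\]

\emph{Case $L_0\neq L$.} Split $\xi+L$ into cosets of $L_0$. On each coset, $Q$ is a constant plus $Q(\xi_0+h)$ with $h\in L_0$, where $\xi_0\in L_0^*$ is the orthogonal projection of a coset representative. We compare \eqref{major} at $\alpha$ with \eqref{major} at $0$, use \eqref{gauss} and $j\geq3$, and sum over the cosets. This gives
\[
|\Theta_{L,\xi}(\alpha)|\ll\Theta_{L,\xi}(0)
\left(\Big(\frac{(q,\det L_0)}{q}\Big)^{3/2}(1+t|\beta|)^{-3/2}+t^{-1}\right).
\]
Here $\Theta_{L,\xi}(0)\ll V_L(t)$ by \eqref{gon}. The divisor bound gives
\[
\sum_{q\leq R}q\Big(\frac{(q,\det L_0)}{q}\Big)^{3/2}\ll Rt^\eps .
\]
Hence the major arcs contribute $\ll Rt^{\eps-1}V_L(t)$.

The factor $R$ is compensated by the long direction of $L$. Indeed, in this case $\lambda_\rho>t^{1-\eps}R^{-2}$. So \eqref{gon} and Lemma~\ref{lower} give
\[
V_L(t)\ll(t/R)^{\frac{\rho-1}2}\,Rt^{\eps}\,V_L(R)\ll t^{\frac{\rho-1}2+\eps}R^{3/2}\,\Sigma .
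\]
As $R^{5/2}=t^{1/2}$, the contribution is $\ll t^{\rho/2-1+2\eps}\,\Sigma$. Replacing $\eps$ by $\eps/2$ completes the proof.\qed

\end{document}
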